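\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{Lemma}{Lemma}
\newcommand{\bpr}{{\bf Proof. }}
\newcommand{\qed}{\ $\Box$\par\medskip}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Gm{\mathbb G_m}
\def\G{\mathcal G}
\def\E{\mathcal E}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\s{\mathfrak s}
\def\red{{\rm red}}
\def\eps{\varepsilon}
\def\tw{{}^{\tau}\!}

\title{Linear groups have finitely many fields of invariants\\ of each transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Different linear groups can have the same rational invariants. Solomon classified such coincidences between a group and a subgroup for connected irreducible groups and for connected orthogonal groups. We show that, up to isomorphism of fields, coincidence is the rule. For every $d$, only finitely many fields of transcendence degree $d$ have the form $\C(V)^G$. Here $V$ runs over all finite dimensional complex vector spaces, and $G$ over all subgroups of $GL(V)$, which need not be connected or reductive.
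\end{abstract}

\section{Introduction}

\subsection{Setting the problem}
Let $V$ be a finite dimensional complex vector space, and let $G\subset GL(V)$ be a subgroup. Write $\nu(G,V)$ for the transcendence degree of the field of rational invariants $\C(V)^G$.

How much does this field remember about $G$? Solomon \cite{Sol1,Sol2} asked when a subgroup $H\subsetneq G$ has the same field, and answered for connected irreducible groups and for connected reductive orthogonal groups. There are many more coincidences if the space is allowed to change. For instance, castling transforms produce infinitely many irreducible groups with isomorphic fields of invariants. This suggests counting the fields rather than the groups.

\begin{dfn}
An extension of $\C$ is a linear field if it is $\C$-isomorphic to $\C(V)^G$ for some $V$ and some subgroup $G\subset GL(V)$.
\end{dfn}

The groups with $\nu(G,V)=d$ have unbounded dimension, and the non-reductive ones depend on continuous parameters. Linear fields are unirational, but unirational fields also depend on continuous parameters, already for $d=3$ \cite{CG}. We prove that there are nevertheless only finitely many linear fields for each $d$.

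\subsection{Background}
For $d\le2$ the only linear field is $\C(x_1,\dots,x_d)$, by the theorems of L\"uroth and Castelnuovo. Fields of invariants of triangular groups are rational for all $d$ (Miyata \cite{Miy}, Vinberg \cite{Vin}). Saltman \cite{Sal} in 1984 found finite groups whose fields of invariants are not rational; see \cite{CTS} for a survey.

The closest finiteness results that we know concern quivers. Schofield \cite{Sch} in 2001 showed that the moduli space attached to a Schur root is birational to a space of tuples of matrices up to conjugation. This gives finitely many such fields in each dimension. Domokos \cite{Dom} in 2023 proved finiteness of the moduli spaces themselves, for stable dimension vectors in Kac's fundamental set.

We use several classical ideas. We pass along a composition series, as in \cite{Miy,Vin}. We apply castling transforms and then count dimensions, as in \cite{AVE,Ela,SK}. Our reduced pairs are modelled on the reduced triplets of \cite{SK} and on the fundamental set of \cite{Kac}.

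\subsection{Geometric meaning}
A group and its Zariski closure have the same invariants, so assume that $G$ is closed. Then $\C(V)^G$ is the function field of a variety parametrizing the orbits in general position. The proof keeps track of the stabilizers as well, and for this we use gerbes.

An integral algebraic stack of finite type over a field has a dense open substack which is a gerbe over a variety. Its fibre over the generic point is a gerbe over a field, called the {\it generic gerbe} of the stack. The generic gerbe of $[V/G]$ is a gerbe over $\C(V)^G$.

For a gerbe $\G$ over a field, let $\G^\red$ be the gerbe obtained by dividing all automorphism groups by their unipotent radicals. This is a case of rigidification, see \cite[Appendix A]{AOV}.

Let $Y$ be a smooth irreducible variety. An open subset of $Y$ is {\it big} if its complement has codimension at least $2$.

\begin{dfn}
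A gerbe over $Y$ is regular, with group $\tilde L$, if \'etale locally on $Y$ it is isomorphic to $Y\times B\tilde L$, where $\tilde L$ is a complex linear algebraic group.

A gerbe $\G$ over a field $K$ is unramified on $Y$ if, for some $\C$-isomorphism $K\cong\C(Y)$, the gerbe $\G^\red$ is the generic fibre of a regular gerbe over a big open subset of $Y$.
\end{dfn}

The generic fibre of any regular gerbe over $Y$ is unramified on $Y$, because the unipotent radical can be divided out over all of $Y$.

\subsection{Main results}

\begin{thm}\label{main}
For every $d$ there are only finitely many linear fields of transcendence degree $d$, up to $\C$-isomorphism.
\end{thm}

\begin{cor}
Fix $d$.

(i) There is a number $c(d)$ such that every linear field of transcendence degree $d$ has a purely transcendental extension $\C(x_1,\dots,x_d)$ of $\C$ as an overfield of degree at most $c(d)$.

(ii) The $d$-dimensional rational quotients $H\backslash GL_n/K$, for all $n$ and all closed subgroups $H,K$, form finitely many birational classes.

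(iii) The complex Lie algebras of index at most $d$ have only finitely many fields of rational coadjoint invariants, up to isomorphism.
\end{cor}

\bpr For (i), note that each of the finitely many fields is unirational. For (ii), let $H\times K$ act on $n\times n$ matrices. For (iii), take the coadjoint representation.\qed

Theorem~\ref{main} is a special case of a relative statement, which is better suited to induction. An {\it affine bundle} is a torsor under a vector bundle, called its {\it linear part}.

\begin{thm}\label{rel}
For every smooth irreducible variety $Y$ and every $e\ge0$ there is a finite set $\Phi(Y,e)$ of smooth irreducible varieties with the following property. Let $\G$ be a gerbe over $K$ which is unramified on $Y$. Let $\A\to\G$ be an affine bundle, and let its generic gerbe $\G'$ be a gerbe over $K'$. If ${\rm tr.deg}\,K'/K=e$, then $\G'$ is unramified on a member of $\Phi(Y,e)$.
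\end{thm}

To obtain Theorem~\ref{main}, take $Y$ to be a point, $\G=BG$ and $\A=[V/G]$. The proof does not give a list of the fields, or an explicit bound for their number.

\section{Notation and agreements}

Groups are complex linear algebraic groups, and reductive groups may be disconnected. Stacks are of finite type and have affine stabilizers. Torsors, cohomology and the word ``locally'' refer to the \'etale topology.

$L^0$ is the identity component of $L$, and $\Sigma_k$ is the symmetric group.

For an irreducible $L$-variety $X$ we put $\nu(L,X)={\rm tr.deg}\,\C(X)^L$.

$Y$ always denotes a smooth irreducible variety.

The {\it monomial group} is $\Gm^k\rtimes\Sigma_k$. It acts on $\Gm^k$.

\section{Where is the difficulty}

A composition series of $V$ expresses $\C(V)^G$ as the top of a tower of fields. At each step a form of the current stabilizer in general position acts on an affine space. At most $d$ steps increase the transcendence degree, but the number of the other steps is unbounded.

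These other steps change the stabilizer, and so they change the way in which later steps are twisted. For example, let $SO_n$ act on $n-2$ vectors. The generic stabilizer is a torus, split by a square root of plus or minus the Gram determinant. If square roots of arbitrary functions could arise in this way, there would be infinitely many possible twists. This is why Theorem~\ref{rel} controls ramification.

There is a second difficulty. The stabilizers may be disconnected, and their forms non-split, even if $G$ is connected. An irreducible step can therefore consist of arbitrarily many summands for the identity component. We show that, after some reductions, only tori and certain cycles of factors $SL_n$ give infinite families. We treat these two cases separately.

\section{Preliminaries}

\subsection{Standard facts}

(F1) The variety $Y$ has finitely many \'etale covers of each degree. For a finite \'etale group scheme $\mathcal F$ over $Y$, the set $H^1(Y,\mathcal F)$ is finite. If $\mathcal F$ is commutative, so is $H^2(Y,\mathcal F)$. By purity, these sets do not change if $Y$ is replaced by a big open subset. The same purity holds for $H^1$ of a torus split by a finite \'etale cover. See \cite{Mil}.

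(F2) If $\tilde L$ is reductive, then the scheme of homomorphisms from $\tilde L$ to a group $R$ is a disjoint union of open $R$-orbits \cite{Bri}.

(F3) Let $\s\subset\mathfrak{sl}(E)$ be simple and irreducible. If $\s$ is not $\mathfrak{sl}(E)$, $\mathfrak{so}(E)$ or $\mathfrak{sp}(E)$, then $\dim\s<3\dim E$. If moreover $\dim E\le2\dim\s$, then, with finitely many exceptions, $\s$ is classical with natural module $E_0$, and $E$ or $E^*$ is a constituent of $E_0\otimes E_0$ or $E_0\otimes E_0^*$. This follows from Weyl's formula; the modules with $\dim E\le\dim\s$ are listed in \cite{AVE,SK}.

\subsection{Twisting}\label{twist}

Let a reductive group $L$ act on a smooth irreducible variety $X$. A non-empty invariant open subset $X^0$ is {\it good}, with {\it base} $B$, if there is an invariant morphism from $X^0$ to an algebraic space $B$ which locally on $B$ has the form $B\times L/L_*\to B$.

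\begin{Lemma}\label{good}
(a) An open orbit is good.

(b) If a stabilizer in general position exists, then there is a largest good subset.

(c) If $X^0\to B$ is a smooth affine surjection of varieties whose fibres are orbits, then $X^0$ is good.
\end{Lemma}

\bpr Part (a) is clear. In (b), some open subset $X^0$ has a smooth geometric quotient $B$ and has all stabilizers conjugate to $L_*$. After shrinking $B$, the surjection $(X^0)^{L_*}\to B$ has local sections, and they trivialize $X^0$. A union of good subsets is good. Part (c) follows from Luna's slice theorem \cite{Lun}, since the orbits are closed and the slice representations are trivial.\qed

Let $\G$ be a regular gerbe over $Y$ with group $\tilde L$. We consider $R$-torsors on $\G$ in two situations. Either $\tilde L$ is reductive and $R=GL(U)$, so that we have a vector bundle; or $R$ is a monomial group, in which case the unipotent radical of $\tilde L$ maps trivially to $R$.

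By (F2), the torsor is locally induced by a constant homomorphism $\tilde L\to R$. Let $L\subset R$ be its image, which is reductive and well defined up to conjugacy. Let $N$ be the normalizer of $L$ in $R$. The points of the torsor at which the automorphism group has image $L$ form an $N$-torsor $\tau$ on $\G$.

For an $N$-variety $X$, let $\tw X\to\G$ be the associated bundle. Locally on $Y$ it is $Y\times[X/\tilde L]$. The $N/L$-torsor induced by $\tau$ descends to $Y$.

\begin{Lemma}\label{tw}
Let $X^0\subset X$ be $N$-invariant and good for $L$, with base $B$. Suppose that $N/L$ acts on $B$ through a quotient $H$, and let $Q\to Y$ be the induced $H$-torsor. Then $\tw X^0$ is a regular gerbe over $(Q\times B)/H$.
\end{Lemma}

\bpr Locally on $Y$, the natural morphism is $Y\times[X^0/\tilde L]\to Y\times B$.\qed

We call a collection of integral stacks {\it bounded} if there are finitely many smooth irreducible varieties such that each stack has a dense open substack which is a regular gerbe over a big open subset of one of them.

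\begin{Lemma}\label{bdd}
Fix $Y$, and apply Lemma~\ref{tw} to gerbes over big open subsets of $Y$. Suppose that the pairs $(H,B)$ lie in a finite list, and that each $Q$ agrees on a big open subset with one of finitely many torsors. Then the stacks $\tw X$ form a bounded collection.
\end{Lemma}

\bpr The spaces $(Q\times B)/H$ are smooth, irreducible and flat over $Y$. So big open subsets of $Y$ have big preimages. Choose a dense open affine subvariety in each of the finitely many reference spaces.\qed

\subsection{Blocks}\label{blocks}

Let $L\subset GL(U)$ be a reductive group whose normalizer $N$ is irreducible. Fix a decomposition $U=U_1\oplus\dots\oplus U_k$ into nonzero subspaces permuted by $N$, with $k$ as large as possible. We call the $U_j$ {\it blocks}. They are permuted transitively, and $N^0$ preserves each of them. Let $Z=\Gm^k$ act by scalars on the blocks, and put
\[
S=[L^0,L^0],\qquad X=\P(U_1)\times\dots\times\P(U_k).
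\]

\begin{Lemma}\label{jordan}
(a) A normal subgroup of $N$ or of $NZ$ that preserves every block is isotypic on every block. If it is commutative, it lies in $Z$. In particular, $L^0\subset SZ$ and $\nu(S,X)\le\nu(L,U)$.

(b) For given $\dim U$ there are finitely many triples $(NZ,LZ,Z)$ up to conjugacy.
\end{Lemma}

\bpr (a) Otherwise the isotypic components of the blocks would give a finer decomposition permuted by $N$. For the last statement, take the connected center of $L^0$.

(b) Let $N_s=[N^0,N^0]$. By (a), $(NZ)^0=N_sZ$. Let $F$ consist of the elements of $NZ$ that commute with $N_sZ$ and have determinant $1$ on every block. This is a finite normal subgroup.

By Jordan's theorem, $F$ has a commutative normal subgroup $F_0$ of bounded index $c$. The $c$-th powers generate a commutative characteristic subgroup of $F$, which lies in $Z$ by (a). Hence $F$ has bounded exponent. Since $F_0$ is diagonalizable, $|F|$ is bounded.

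The group $NZ/FN_sZ$ embeds in ${\rm Out}(N_s)\times\Sigma_k$. Thus $NZ$ has a bounded number of components. There are finitely many pairs $(N_s,Z)$ up to conjugacy, and a linear algebraic group has finitely many conjugacy classes of subgroups of a given finite order. This leaves finitely many pairs $(NZ,Z)$. Finally, $NZ/Z$ has semisimple identity component, so it has finitely many closed normal subgroups.\qed

Let $S_1,\dots,S_r$ be the simple factors of $S$ that act nontrivially on $U_1$. By Lemma~\ref{jordan},
\[
U_1=E_1\otimes\dots\otimes E_r\otimes M,
\]
where $E_i$ is an irreducible module of $\s_i={\rm Lie}\,S_i$, and $M$ is a trivial module. Put $u=\dim U_1$ and $u_i=\dim E_i$, and order the factors so that $u_1\ge\dots\ge u_r\ge2$. Let $v_i$ be the number of blocks on which $S_i$ acts nontrivially. Put
\[
\gamma_i=\begin{cases}1&\text{if }\s_i=\mathfrak{sl}(E_i),\\ 1/2&\text{if }\s_i\ne\mathfrak{sl}(E_i)\text{ is }\mathfrak{so}(E_i)\text{ or }\mathfrak{sp}(E_i),\\ 0&\text{otherwise.}\end{cases}
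\]

Call $S_i$ {\it single} if none of the other factors $S_1,\dots,S_r$ is $N$-conjugate to it. In that case exactly one conjugate of $S_i$ acts nontrivially on each block, and the normalizer of $S_i$ in $N$ is transitive on the $v_i$ blocks where $S_i$ acts. So the nontrivial $\s_i$-constituents of $U$ are twists of $E_i$ by automorphisms, and those that occur have equal multiplicities.

A single factor is a {\it triality factor} if $\s_i=\mathfrak{so}_8$, $u_i=8$, and two non-isomorphic twists occur.

\begin{dfn}\label{reduced}
The pair $(L,U)$ is reduced if every single factor $S_i$, other than a triality factor, satisfies
\begin{equation}\label{red}
v_iu/u_i\ge2\gamma_iu_i.
\end{equation}
It is cyclic if $U_1=E_1\otimes E_2$, $u_1=u_2$, $\gamma_1=\gamma_2=1$ and $v_1=v_2=2$.
\end{dfn}

\section{Outlines}\label{out}

In this section we state three propositions and deduce Theorem~\ref{rel} from them. They are proved in sections~\ref{num}, \ref{proj} and~\ref{tori}. The first is used only to prove the second.

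\subsection{Three particular cases}

\begin{prop}\label{numprop}
For every $d$ there is a constant $c$ such that every reduced pair with $0<\nu(S,X)\le d$ either has $\dim U\le c$, or is cyclic with $u\le c$.
\end{prop}

Consider a vector bundle on a regular gerbe with reductive group, and define $L,N,\tau$ as in section~\ref{twist}. Call the bundle {\it terminal} if $N$ is irreducible, and either $(L,U)$ is reduced or $\nu(S,X)=0$.

\begin{prop}\label{projprop}
Fix $Y$ and $e$. Consider all terminal bundles with $\nu(L,U)\le e$ on gerbes over big open subsets of $Y$. Each can be replaced, over a smaller big open subset, by a bundle with the same generic fibre, so that the stacks $\tw X$ form a bounded collection.
\end{prop}

\begin{prop}\label{torprop}
Fix $Y$ and $e$. Consider all torsors under monomial groups, with $\nu(L,\Gm^k)\le e$, on regular gerbes over big open subsets of $Y$. There is a finite set of varieties such that the generic gerbe of each $\tw\Gm^k$ is unramified on one of them.
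\end{prop}

\subsection{Proof of Theorem~\ref{rel}}

Let $\E=\tw U$ be terminal with $\nu(L,U)=e$, and replace it as in Proposition~\ref{projprop}. Let $U^\times$ be the set of vectors with a nonzero component in every block. Then $\tw U^\times$ is dense in $\E$. It is the bundle over $\tw X$ with fibre $\Gm^k$ associated with a torsor under the monomial group, namely the ordered frames of the $k$ tautological lines. Proposition~\ref{torprop} now gives a finite set $\Psi(Y,e)$ such that the generic gerbe of every such $\E$ is unramified on one of its members.

Put $\Phi(Y,0)=\{Y\}$, and for $e>0$ put
\[
\Phi(Y,e)=\Psi(Y,e)\ \cup\bigcup_{0<e_1<e}\ \bigcup_{Y_1\in\Phi(Y,e_1)}\Phi(Y_1,e-e_1).
\]
We prove the theorem by induction on $e$, and for fixed $e$ by induction on the rank of the linear part $\E$ of $\A$. Rank $0$ is trivial.

\medskip
{\it Step 1: the linear part is reducible.} Let $0\ne\E_1\subsetneq\E$ be a subbundle. Let $\G_1$ be the generic gerbe of $\A/\E_1$, and let its field have transcendence degree $e_1$ over $K$. The restriction of $\A$ to $\G_1$ is an affine bundle with generic gerbe $\G'$. Both bundles have smaller rank. By induction, $\G'$ is unramified on a member of $\Phi(Y_1,e-e_1)$ for some $Y_1\in\Phi(Y,e_1)$. This set lies in $\Phi(Y,e)$, also when $e_1$ is $0$ or $e$. From now on $\E$ is irreducible.

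\medskip
{\it Step 2: the unipotent radical.} The vectors fixed by the unipotent radical of the inertia of $\G$ form a nonzero subbundle of $\E$, hence all of $\E$. So this radical acts on $\A$ by translations. These translations form a subbundle, which is $\E$ or $0$.

In the first case $\A$ is a gerbe over $K$, and its automorphism groups map onto those of $\G^\red$ with unipotent kernel. Then $e=0$ and $\A^\red=\G^\red$, and we are done.

In the second case $\A$ is pulled back from $\G^\red$. Replacing $\G$ by $\G^\red$ changes neither $K'$ nor $(\G')^\red$. Vector bundles on $\G^\red$ are completely reducible, so $\A$ now has a section, and $\A=\E$.

Extend $\G$ to a regular gerbe over a big open subset of $Y$, still denoted by $\G$. Extend $\E$ to a torsion-free coherent sheaf on it. This sheaf is a vector bundle over a smaller big open subset. In the notation of section~\ref{twist}, $\E=\tw U$ and $e=\nu(L,U)$. The group $N$ is irreducible, since an $N$-submodule gives a subbundle.

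If $e=0$, then $L$ has an open orbit in $U$, and Lemma~\ref{tw} shows that $\G'$ is unramified on $Y$. If $e>0$ and $\E$ is terminal, we use $\Psi(Y,e)$.

Otherwise $\nu(S,X)>0$, and some single factor $S_i$, not a triality factor, violates (\ref{red}). Put $E=E_i$, $n=u_i$ and $f=v_iu/u_i$, so that $f<2\gamma_in$. Let $S_0$ be the product of the $N$-conjugates of $S_i$. Then $U$ is a direct sum of subspaces, one for each conjugate. Either all of them have the form
\[
E\otimes F,\qquad\dim F=f,
\]
or $\gamma_i=1$, $n\ge3$, and all have the {\it mixed} form
\[
(E\otimes F_1)\oplus(E^*\otimes F_2),\qquad\dim F_1=\dim F_2=f/2<n.
\]
The group $N$ permutes these tensor products and respects their tensor structure. In the unmixed case $f\ne n$, for otherwise $S_0Z$ would have a dense orbit in $U$.

\medskip
{\it Step 3: the mixed case, and the case $f<n$.} A general vector of $U$ consists of injective maps $F^*\to E$, or of pairs of injective maps $F_1^*\to E$ and $F_2^*\to E^*$. Their images define an $N$-equivariant rational map from $U$ to a product of Grassmannians of proper subspaces.

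The group $S_0$ has an open orbit $O$ in this product. It consists of all subspaces, of the subspaces on which the invariant form has maximal rank, or of the pairs of subspaces in perfect duality, according to the case. Thus $U$ is $N$-equivariantly birational to a vector bundle over $O$ of rank less than $\dim U$. By Lemma~\ref{tw}, $\tw O$ is a regular gerbe over the same base as $\G$. So $\G'$ is the generic gerbe of a bundle of smaller rank on a gerbe unramified on $Y$, and induction applies.

\medskip
{\it Step 4: castling.} It remains to consider the unmixed case with $\gamma_i=1$ and $n<f<2n$. Let $\check U$ be obtained from $U$ by replacing each $E\otimes F$ with $\C^{f-n}\otimes F^*$. Let $\check S_0$ be the corresponding product of groups $SL_{f-n}$. Let $U^{\max}$ and $\check U^{\max}$ be the sets of tuples of maps of maximal rank.

The groups $S_0$ and $\check S_0$ act freely on these sets, with the same quotient $\Omega$. It is a product of cones of nonzero decomposable vectors in $\Lambda^nF\cong\Lambda^{f-n}F^*$. The linear groups $GL_n\otimes GL(F)$ and $GL_{f-n}\otimes GL(F^*)$ induce the same group of transformations of such a cone, with kernels $SL_n$ and $SL_{f-n}$. Allowing permutations of the summands and taking a fibre product, we get an extension
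\[
1\to\check S_0\to\check N\to N/S_0\to1
\]
which acts linearly on $\check U$ and induces the given action on $\Omega$.

The simply connected group $S_0$ lifts uniquely to a normal subgroup of $\tilde L$. Divide the inertia of $\G$ by this subgroup, and call the result $\G_0$. The torsor $\tau$ induces an $N/S_0$-torsor on $\G_0$. Put $\check\G=\G_0\times_{B(N/S_0)}B\check N$. Locally on $Y$ all these data are constant, so $\check\G$ is a regular gerbe over the same base as $\G$.

It carries a vector bundle $\check\E$ with fibre $\check U$. The loci of maximal rank in $\E$ and in $\check\E$ are both isomorphic to the bundle over $\G_0$ with fibre $\Omega$. So $\E$ and $\check\E$ have the same generic gerbe. Since $\dim\check U<\dim U$, induction applies.\qed

\section{Reduced pairs}\label{num}
Here we prove Proposition~\ref{numprop}.

Let $(L,U)$ be reduced, with $0<\nu(S,X)\le d$. Let $o_i\le\dim S_i$ be the dimension of a general $S_i$-orbit in $U$, and put $\ell_i=o_i/v_i$. The sum of such orbit dimensions over all simple factors of $S$ is $k\sum\ell_i$. Therefore
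\begin{equation}\label{eps}
d\ge\nu(S,X)\ge k\eps,\qquad\text{where }\eps=u-1-\sum_{i=1}^r\ell_i.
\end{equation}
Also, $\nu(S,X)$ is at least the value of $\nu$ on the product of any subset of the factors $\P(U_j)$.

Join two blocks if some simple factor acts nontrivially on both. The connected components for this relation are permuted transitively by $N$, and $\nu(S,X)$ is the sum of their contributions. So there are at most $d$ components.

If $r\ge1$, put $w=u/u_1$. If $r\ge2$, put $n=u_2$ and $t=w/n$.

Suppose that $S_1$ is single, is not a triality factor, and has $\gamma_1>0$. Define
\[
\varphi(x)=xw-\frac{x^2-1}{v_1}\ \text{ if }\gamma_1=1,\qquad
\varphi(x)=xw-\frac{x(x+1)}{2v_1}\ \text{ if }\gamma_1=\frac12.
\]
By (\ref{red}), $\varphi$ is non-decreasing on the integers $1\le x\le u_1$, and it is strictly increasing if $\gamma_1=1$. Hence
\begin{equation}\label{phi}
u-\ell_1\ge\varphi(u_1)\ge\varphi(x)\qquad(1\le x\le u_1).
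\end{equation}

\begin{Lemma}\label{key}
If $r\ge2$ and $v_1w\ge4$, then $u-\ell_1\ge nw-(n^2-1)/v_1$. Equality implies $\gamma_1=1$ and $u_1=n$.
\end{Lemma}

\bpr If $S_1$ is not single, then $\dim S_1\le n^2-1$, and both statements follow. Assume that it is single.

If $\gamma_1=1$, use (\ref{phi}) with $x=n$. If $\gamma_1=1/2$ and there is no triality, use $x=n$ for $n\ge3$, and $x=3$ for $n=2$. In both cases the inequality is strict.

In the remaining cases it is enough to check that
\begin{equation}\label{enough}
v_1w(u_1-n)>\dim S_1-n^2+1.
\end{equation}
Let $\gamma_1=0$. Then $4u_1-\dim S_1>5$. This follows from (F3) if $u_1\ge5$, and otherwise $u_1=4$ and $\dim S_1=3$. Since $5\ge4n-n^2+1$, we get (\ref{enough}).

For a triality factor $v_1\ge2$, and (\ref{enough}) reads $v_1w(8-n)>29-n^2$. This holds unless $n=w=v_1=2$. In that case the Gram matrices of the two blocks give six independent invariants of $S_1$, so $u-\ell_1\ge3>5/2$.\qed

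Under the assumptions of Lemma~\ref{key} we obtain
\begin{equation}\label{lower}
\eps\ge n^2t-1-(n^2-1)\Big(\frac1{v_1}+\frac1{v_2}\Big)-\sum_{i\ge3}\frac{u_i^2-1}{v_i}.
\end{equation}

\begin{Lemma}\label{ubound}
The number $u$ is bounded in terms of $d$.
\end{Lemma}

\bpr Suppose that there is a sequence of pairs with $u\to\infty$. We pass to subsequences freely. By (\ref{eps}), $\eps\le d$, and in particular $r\ge1$.

\medskip
{\it Case A: $u_2\cdots u_r$ is bounded} (this includes $r=1$). Then $u-\ell_1$ is bounded. Hence $u_1\to\infty$, and $S_1$ is single. If $\gamma_1>0$, then (\ref{phi}) gives $u-\ell_1\ge(u-w)/2\to\infty$. So $\gamma_1=0$ and
\[
\dim S_1\ge v_1(wu_1-O(1)).
\]
By (F3), $S_1$ is classical, its rank tends to infinity, and $E_1$ consists of tensors of order two. We have $\dim S_1\sim2u_1$ for the modules $S^2E_0$ and $\Lambda^2E_0$ of $SL(E_0)$ and their duals, and $\dim S_1\sim u_1$ otherwise. So $v_1w\le2$.

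Let $W$ be the sum of the blocks on which $S_1$ acts nontrivially. Then $\nu(S_1,W)=v_1(u-\ell_1)$ is bounded. Up to duality, $W$ is one of the following.

\begin{itemize}
\item The adjoint module of $SL(E_0)$, or the nontrivial constituent of $S^2E_0$ or $\Lambda^2E_0$ for $SO(E_0)$ or $Sp(E_0)$.
\item The module $T\oplus T^*$ or $T\oplus T$ of $SL(E_0)$, where $T=S^2E_0$ or $\Lambda^2E_0$, except for $\Lambda^2E_0\oplus\Lambda^2E_0$ with $\dim E_0$ odd.
\item The module $S^2E_0$ or $\Lambda^2E_0$ of $SL(E_0)$, or $\Lambda^2E_0\oplus\Lambda^2E_0$ with $\dim E_0$ odd.
\end{itemize}

In the first two cases a general vector defines an operator on $E_0$: the tensor itself, or the product or ratio of the two tensors. Its characteristic polynomial shows that $\nu(S_1,W)\ge\lfloor\frac12\dim E_0\rfloor-1\to\infty$. In the third case $S_1$ has a dense orbit in $\P(W)$ (see \cite{SK}; for the last module, use the normal form of a general skew pencil of odd size). Since $S_1$ is single, $\nu(S,X)=0$. Both conclusions are contradictions.

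\medskip
{\it Case B: $u_2\cdots u_r\to\infty$ and $t\ge3$.} We have
\[
\sum_{i\ge3}(u_i^2-1)\le(n+1)\sum_{i\ge3}(u_i-1)\le(n+1)(t-1).
\]
So (\ref{lower}) gives $\eps\ge(t-3)(n^2-n-1)+n^2-2n-1$, which tends to infinity with $nt$.

\medskip
{\it Case C: $t\le2$ and $n\to\infty$.} If $S_1$ is not single and $\gamma_1>0$, then $u_1=n$, because $E_1$ is a smallest nontrivial module of $\s_1$. Using this, (\ref{phi}) with $x=n$, and (F3), we get
\[
\eps\ge(t-a_1-a_2)n^2-O(n),\qquad a_i=\gamma_i/v_i\in\{0,1,\tfrac12,\tfrac13,\dots\}.
\]
The coefficient of $n^2$ is at least $1/6$, except in the four situations below. Note that $a_1\ge t/2$ implies $u_1=n$, by (\ref{red}) or by the preceding remark.

(1) $t=2$ and $a_1=a_2=1$. A block is $\C^n\otimes\C^n\otimes\C^2$. The determinant of a pencil is a general binary form of degree $n$, so $\nu(S,X)\ge n-3$.

(2) $t=1$ and $a_1=a_2=1/2$. Every block consists of $n\times n$ matrices. Every factor is either an $SL_n$ acting on two blocks, or an $SO_n$ or $Sp_n$ acting on one block. So a connected component is a cycle or a path. Composing the matrices along a cycle gives a general element of a component of ${\rm Aut}(\mathfrak{sl}_n)$, up to conjugacy. Along a path, we transport the two invariant forms at its ends to one space, where they are in general position. In both cases eigenvalues give $\nu(S,X)\ge\lfloor n/2\rfloor-1$.

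(3) $t=1$, some $a_i=1$, and the factors are not single. Then $S_1$ and $S_2$ are conjugate and act on one block only. So each block is $\C^n\otimes\C^n$ with its own $SL_n\times SL_n$, and $\nu(S,X)=0$.

(4) $t=1$, some $a_i=1$, and the factors are single. By (\ref{red}), $i=2$ and $u_1\ge2n$. If $\gamma_1=0$, then $\eps\ge2n(n-3)-n^2\to\infty$. Otherwise (\ref{red}) gives $v_1\ge4\gamma_1$, and (\ref{phi}) with $x=2n$ gives
\[
\eps\ge(1-4\gamma_1/v_1)n^2-O(n).
\]
Hence $v_1=4\gamma_1$, and then $u_1=2n$ by (\ref{red}). The blocks on which $S_1$ acts define four general $n$-planes in $\C^{2n}$, or two general $n$-planes in an orthogonal or symplectic $\C^{2n}$. In the second case add their orthogonal complements. The eigenvalues of the cross-ratio operator of the four planes give $\nu(S,X)\ge\lfloor n/2\rfloor$.

All four situations contradict $0<\nu(S,X)\le d$.\qed

{\bf Proof of Proposition~\ref{numprop}.} By Lemma~\ref{ubound}, it remains to bound $k$ when the pair is not cyclic.

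Suppose that at most one $v_i$ exceeds $1$. Let $S'$ be the product of the simple factors of $S$ that act on one block only. It has no dense orbit in $\P(U_1)$, since $\nu(S,X)>0$. So $\nu(S',X)\ge k$. Each connected component has at most one further factor, of dimension less than $u^2$. Hence $d\ge k-du^2$.

Now suppose that at least two of the $v_i$ exceed $1$. Then $v_1w\ge4$, and (\ref{lower}) applies. If $r\ge3$, then $t\ge2^{r-2}\ge r-1$ and $\sum1/v_i\le r-1$. So
\[
\eps\ge(r-1)n^2-1-(r-1)(n^2-1)\ge1.
\]
If $r=2$, then
\[
\eps\ge(t-1)n^2+(n^2-1)\Big(1-\frac1{v_1}-\frac1{v_2}\Big).
\]
This is at least $1/2$ unless $t=1$ and $v_1=v_2=2$. In that case $2\eps$ is a non-negative integer. If it is zero, then $o_2=n^2-1$ and equality holds in Lemma~\ref{key}, so the pair is cyclic. In all other cases $\eps\ge1/2$, and $k\le2d$ by (\ref{eps}).\qed

\section{Products of projective spaces}\label{proj}
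Here we prove Proposition~\ref{projprop}.

By Lemma~\ref{jordan}, $\nu(S,X)\le e$. By Proposition~\ref{numprop} there are three cases, and in each we check the assumptions of Lemma~\ref{bdd}.

\medskip
{\it The case $\nu(S,X)=0$.} Take for $X^0$ the open orbit. Then $B$ is a point and $H$ is trivial.

\medskip
{\it The cyclic case.} The simple factors are copies of $SL_n$, with $n$ bounded. They are the vertices of $c\le e$ cycles, whose edges are the blocks.

The stabilizer of an invertible matrix in $\P(E_1\otimes E_2)$ is the graph of an isomorphism $\s_1\to\s_2$. This identifies the invertible matrices with a component of the variety of such isomorphisms, compatibly with $N$. Composition around a cycle gives an element of a component $A$ of ${\rm Aut}(\mathfrak{sl}_n)$, and $A$ is the same for all cycles. Two tuples of invertible matrices lie in one $S$-orbit if and only if their images in $A^c$ are conjugate under $PGL_n^c$.

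General elements of $A$ are semisimple. Let $B_1$ be the principal Luna stratum of $A/\!/PGL_n$. Its preimage in $A$ is smooth and affine over $B_1$, and the fibres are orbits. We obtain an $N$-invariant open subset $X^1\subset X$ and a smooth affine surjection $X^1\to B_1^c$ whose fibres are $S$-orbits.

An element of $N$ permutes the cycles, and on each of them it changes the composition by conjugation in ${\rm Aut}(\mathfrak{sl}_n)$ and possibly by inversion. So $N$ acts on $B_1^c$ through a subgroup of a finite group that depends only on $n$, $A$ and $c$.

Let $N_1$ and $\Gamma$ be the images of $N$ and $L$ in ${\rm Aut}(B_1^c)$. Let $X^0$ be the preimage of the locus where $\Gamma$ acts freely, let $B$ be the quotient of this locus by $\Gamma$, and put $H=N_1/\Gamma$. The set $X^0$ is good by Lemma~\ref{good}(c). The pairs $(H,B)$ lie in a finite list. Since $H$ is finite, there are finitely many torsors $Q$ by (F1).

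\medskip
{\it The case of bounded $\dim U$.} By Lemma~\ref{jordan} we may fix $(NZ,LZ,Z)$. The reductive group $LZ$ has a stabilizer in general position on $U$ \cite{Rich,Lun}, hence also on $X$. Let $X^0$ be the largest good subset for $LZ/Z$. It is $N$-invariant. Let $B$ be its base, and put $H=NZ/LZ$. Thus $(H,B)$ is fixed, and it remains to control $Q$.

Let $D={\rm End}_L(U)$. The connected group $D^\times$ lies in $N^0$, so it commutes with $Z$. Hence $D={\rm End}_{LZ}(U)$, and $H$ acts on $D$. Since $L$ is reductive, $N^0=L^0D^\times$. The center of $D^\times$ lies in $Z$ by Lemma~\ref{jordan}(a). Therefore the homomorphism
\begin{equation}\label{isog}
H\to{\rm Aut}(D)
\end{equation}
has finite kernel, and its image has finite index.

The ${\rm Aut}(D)$-torsor induced by $Q$ corresponds to the sheaf of algebras $\D$ formed by the endomorphisms of $\E$. It is an Azumaya algebra of bounded degree over an \'etale cover, of bounded degree, of a big open subset of $Y$. By (F1) there are finitely many such covers. On each of them there are finitely many Brauer classes of order dividing a given $m$, since these come from $H^2(\,\cdot\,,\mu_m)$. A central simple algebra is determined by its class and its degree. So the generic fibres $\D_K$, where $K=\C(Y)$, form finitely many isomorphism classes.

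Choose one sheaf $\D_0$ for each class. Given $\E$, identify $\D_K$ with the generic fibre of the chosen $\D_0$, and put
\[
\E_0=\D_0\cdot\E\subset\E_K.
\]
This is a torsion-free coherent sheaf with the same generic fibre as $\E$. Over a big open subset of $Y$ it is a vector bundle, with the same pair $(L,U)$. Its sheaf of endomorphisms is an order containing $\D_0$. An Azumaya algebra over a normal variety is a maximal order, so this sheaf equals $\D_0$.

After replacing $\E$ by $\E_0$, the ${\rm Aut}(D)$-torsor lies in a finite list. Its reductions to the image of (\ref{isog}) are sections of a finite \'etale cover. The lifts of such a reduction to $H$, if there are any, are obtained from one of them by twisting with $H^1$ of a finite \'etale group scheme. By (F1), there are finitely many torsors $Q$.\qed

\section{Tori}\label{tori}
Here we prove Proposition~\ref{torprop}.

Now $L$ is a subgroup of the monomial group $Z\rtimes\Sigma_k$, where $Z=\Gm^k$, and $N$ is its normalizer there. The group $N$ acts on the variety $X=\Gm^k$ by {\it affine transformations}, that is, by compositions of translations and group automorphisms.

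\medskip
{\it The pairs $(H,B)$.} The torus $X/L^0$ has dimension $m\le e$, and $L$ acts on it through a finite group. Let $T$ be the quotient of $X/L^0$ by the translations in this finite group. Then $N$ acts on $T$ by affine transformations. Let $N_1$ and $\Gamma$ be the images of $N$ and $L$ in $T\rtimes GL_m(\mathbb Z)$.

The linear parts of $N_1$ form a finite group $W$, and $\Gamma$ embeds in $W$. By the Jordan--Zassenhaus theorem there are finitely many $W$ up to conjugacy. For each subgroup $W_1\subset W$ the group $H^1(W_1,T)$ is finite. So there are finitely many $\Gamma$ up to conjugacy by $T$.

Let $Z^L\subset N$ be the centralizer of $L$ in $Z$. It is a product of copies of $\Gm$, indexed by the $L$-orbits on $\{1,\dots,k\}$. It maps onto $(T^\Gamma)^0$, which is the identity component of the normalizer of $\Gamma$ in $T\rtimes W$. Thus $N_1$ is an open subgroup of this normalizer, and there are finitely many choices for it.

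Let $T^{\rm free}\subset T$ be the locus where $\Gamma$ acts freely, and let $X^0\subset X$ be its preimage. Put $B=T^{\rm free}/\Gamma$ and $H=N_1/\Gamma$. The set $X^0$ is good by Lemma~\ref{good}(c), and the pairs $(H,B)$ lie in a finite list. The group $H^0$ is a torus, and $Z^L\to H^0$ is surjective.

\medskip
{\it The torsors $Q$.} By (F1) we may fix $H$ and the $H/H^0$-torsor $Q/H^0$. The latter extends to a finite \'etale cover $Y_1\to Y$, of degree $a$ say. It defines a twisted form $\mathcal T$ of the torus $H^0$, split by $Y_1$.

The N\'eron--Severi group of a smooth compactification of $Y_1$ is finitely generated. Remove from $Y$ the images of finitely many divisors generating it. Then ${\rm Pic}\,Y_1$ becomes a quotient of an abelian variety, so it is divisible. This shrinking of $Y$ depends only on the data that we have fixed.

Let $J\subset H^1(Y,\mathcal T)$ be the image of the norm map from $H^1(Y_1,\mathcal T)$. The source is a power of ${\rm Pic}\,Y_1$, so $J$ is divisible. It contains $aH^1(Y,\mathcal T)$. The quotient $H^1(Y,\mathcal T)/a$ embeds in the finite group $H^2(Y,\mathcal T[a])$. So $J$ has finite index.

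The group $H^1(Y,\mathcal T)$ acts transitively on the classes of $H$-torsors lifting the given $H/H^0$-torsor. By (F1) the same holds for torsors defined over big open subsets, if we identify those that agree on a smaller big open subset. So these torsors form finitely many $J$-orbits.

It remains to show that $Q$ can be moved anywhere in its $J$-orbit without changing the generic gerbe of $\tw X$. Let $\mathcal Z$ be the twisted form of $Z^L$ defined by $\tau$. It descends to the base of the gerbe, because $L$ centralizes $Z^L$. It is the Weil restriction of $\Gm$ from a finite \'etale cover, so its torsors are generically trivial by Hilbert's Theorem 90.

The torus $\mathcal Z$ acts on $\tau$ by automorphisms. Twisting $\tau$ by a $\mathcal Z$-torsor $\xi$ changes neither its local form nor the generic fibre of $\tw X$. It twists $Q$ by the image of $\xi$ in $H^1(Y,\mathcal T)$.

The surjection $Z^L\to H^0$ is equivariant for the finite group $N/(N\cap Z)$. So there is an equivariant homomorphism $H^0\to Z^L$ whose composition with it is the $b$-th power map, for some $b\ge1$. Hence the image of $H^1(\mathcal Z)$ contains $bH^1(Y,\mathcal T)\supset bJ=J$.

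We may therefore assume that $Q$ lies in a finite list, and Lemma~\ref{bdd} finishes the proof. Theorems~\ref{rel} and~\ref{main} follow.\qed

\end{document}
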